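\documentclass[a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem*{thmm}{Theorem}
\newtheorem*{corr}{Corollary}
\newtheorem*{mydef}{Definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\dens}{\mathfrak{d}}
\title{On Analogues of the Omega Theorems of Hardy and Ingham\\ for Rational Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the remainder
\[
R(\lambda)=N(\lambda)-\frac{|P|}{4\pi}\lambda^{2}\pm\frac{|\partial P|}{4\pi}\lambda
\]
in the two-term Weyl law for the Dirichlet or Neumann Laplacian on a polygon $P$. For a square this is essentially the error term of the Gauss circle problem. Hardy and Ingham showed that in this case $R(\lambda)/\lambda^{1/2}$ is unbounded below and above, respectively. We extend both theorems to every rational polygon, although the spectrum is then unknown in general. We prove that $R(\lambda)=\Omega_{-}\big(\lambda^{1/2}(\log\lambda)^{1/4}\big)$; that the negative part of $R(\lambda)/\lambda^{1/2}$ has $L^{q}$-mean $\gg q^{1/4}$ up to height $T$, uniformly for $1\le q\le\log T$; and that $\limsup R(\lambda)/\lambda^{1/2}=+\infty$. The same results hold on every translation surface. The last of them rests on an arithmetic property of translation surfaces: no finitely generated field contains the lengths of almost all the cylinders.
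\end{abstract}

\tableofcontents

\section{Introduction, notation and statement of results}

\subsection{The circle problem as an eigenvalue problem -- Motivation}

Write $\mathcal P(\lambda)=\big|\{n\in\Z^{2}:|n|\le\lambda\}\big|-\pi\lambda^{2}$. The usual size of $\mathcal P(\lambda)$ is $\lambda^{1/2}$. Two classical results say that this size is exceeded in both directions.

\begin{thmm}[Hardy \cite{Ha1,Ha2}; Ingham \cite{In}]
We have
\begin{equation}\label{eq:HI}
\mathcal P(\lambda)=\Omega_{-}\big(\lambda^{1/2}(\log\lambda)^{1/4}\big)\qquad;\qquad\limsup_{\lambda\to\infty}\frac{\mathcal P(\lambda)}{\lambda^{1/2}}=+\infty .
\end{equation}
\end{thmm}

Hardy's estimate was improved by iterated logarithms by Hafner \cite{Haf}, by Soundararajan \cite{So} (without the sign) and by Lamzouri \cite{La}. The exponent $1/4$ is believed to be the true one. Corr\'adi and K\'atai \cite{CK} gave a quantitative form of Ingham's estimate, and Nowak \cite{No} extended Hardy's estimate to lattice points in smooth convex domains.

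The eigenvalues of the Laplacian on the square $(0,\pi)^{2}$ are sums of two squares, and the remainder in its two-term Weyl law is $\frac14\mathcal P(\lambda)+O(1)$. So \eqref{eq:HI} is a statement about the spectrum of one polygon, and one may ask which other polygons satisfy it.

\subsection{The Weyl remainder of a rational polygon}

A polygon is a bounded connected open set $P\subset\R^{2}$ whose boundary consists of finitely many disjoint simple closed polygonal curves. It is \emph{rational} if the linear parts of the reflections in its sides generate a finite group $G\subset O(2)$. For a simply connected polygon this means that all angles lie in $\pi\mathbb Q$.

\begin{mydef}
Let $\lambda_{1}^{2}\le\lambda_{2}^{2}\le\cdots$, with $\lambda_j\geq 0$, be the Dirichlet $(\varepsilon=-1)$ or Neumann $(\varepsilon=1)$ eigenvalues of $P$. For $\lambda\ge0$ put $N(\lambda)=|\{j:\lambda_{j}\le\lambda\}|$ and
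\begin{equation}
R(\lambda)=N(\lambda)-\frac{|P|}{4\pi}\lambda^{2}-\varepsilon\frac{|\partial P|}{4\pi}\lambda .
\end{equation}
\end{mydef}

We also allow $P$ to be a \emph{rational surface}: a closed connected oriented flat surface with cone points and finite rotational holonomy group $G$. Translation surfaces and the surface of a cube are examples. In this case we use the Friedrichs Laplacian and put $|\partial P|=0$.

For rectangles and three special triangles the spectrum is explicit, and the study of $R$ is a lattice point problem. No such description is available for a general rational polygon. Richens and Berry \cite{RB} called these billiards pseudo-integrable. In the physics literature their spectral fluctuations are described by a sum over cylinders of periodic orbits, with diffractive corrections \cite{BPS}.

The closest rigorous result is that of Hillairet \cite{Hi} (see also \cite{FHH}), who found the singularity of the wave trace produced by a fixed cylinder. Such a singularity gives $R(\lambda)=\Omega(\lambda^{1/2})$, by the argument that Eswarathasan, Polterovich and Toth \cite{ETP} use for smooth billiards. To our knowledge nothing stronger was known for a general rational polygon, and the bound $R(\lambda)=O(\lambda^{1/2})$ had not been ruled out.

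\subsection{Statement of results}

In the three theorems below, $P$ is any rational polygon, with either boundary condition, or any rational surface.

\begin{thm}\label{t1}
There is $\beta_{P}>0$ such that, for every large $T$, some $\lambda\in[\sqrt T,T]$ satisfies
\begin{equation}
R(\lambda)\le-\beta_{P}\,\lambda^{1/2}(\log\lambda)^{1/4}.
\end{equation}
\end{thm}

\noindent\textbf{Remark.} The extra iterated logarithms known for the square come from the large multiplicities in its length spectrum. We do not expect them for a typical rational polygon, but we prove no upper bound here.

\medskip
Theorem \ref{t1} is the endpoint case of an estimate for moments.

\begin{thm}\label{t2}
There is $\beta_{P}>0$ such that, for every large $T$ and every $1\le q\le\log T$,
\begin{equation}\label{eq:mom}
\bigg(\frac1T\int_{\sqrt T}^{T}\max\Big\{0,-\frac{R(\lambda)}{\lambda^{1/2}}\Big\}^{q}\,d\lambda\bigg)^{1/q}\ge\beta_{P}\,q^{1/4}.
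\end{equation}
\end{thm}

The third result concerns the opposite sign.

\begin{thm}\label{t3}
We have
\begin{equation}
\limsup_{\lambda\to\infty}\frac{R(\lambda)}{\lambda^{1/2}}=+\infty .
\end{equation}
\end{thm}

\noindent\textbf{Remark.} No genericity or Diophantine condition is placed on the side lengths. The proof of Theorem \ref{t3} gives no rate of growth.

\medskip
Slightly weakened, Theorem \ref{t1} passes to generic polygons.

\begin{corr}
Fix $n\ge3$, a boundary condition, and a positive function $\omega(\lambda)\to\infty$. For a dense $G_{\delta}$ set of simple $n$-gons,
\[
\liminf_{\lambda\to\infty}\frac{\omega(\lambda)R(\lambda)}{\lambda^{1/2}(\log\lambda)^{1/4}}=-\infty .
\]
\end{corr}

\subsection{Organization of the paper}

\noindent\S2. We unfold $P$ to a translation surface and show that short times produce only the main terms.

\medskip\noindent\S3. We express a smoothing of $R$ as a sum over cylinders whose lengths may grow with $\lambda$. As in the proof of the Gutzwiller formula by Combescure, Ralston and Robert \cite{CRR}, the trace is computed with wave packets. No theory of diffraction is needed, because by unitarity it is enough for a packet to avoid the cone points in one direction of time. Packets obstructed in both directions lie along saddle connections, and are rare.

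\medskip\noindent\S4. All cylinders enter with the same sign and phase. Hardy's use of the box principle, in the convolution form found for instance in \cite{Haf}, then gives Theorems \ref{t1} and \ref{t2}.

\medskip\noindent\S5. Ingham's argument uses the linear independence of square roots. We have no list of the cylinder lengths, so we must show that enough different square roots occur. We do this by reducing the periods modulo a prime and applying the theorems of Eskin, Mirzakhani and Mohammadi and of Wright to cyclic covers. Theorem \ref{t3} follows.

\subsection{Notation}

Implied constants may depend on $P$ and on fixed cutoff functions.
\begin{itemize}
\item[I.] A quantity is \emph{negligible} if it is $O_{B}(\lambda^{-B})$ for every $B$. We write $f\lessapprox g$ for $|f|\ll g(\log\lambda)^{O(1)}$.
\item[II.] $\check h(u)=\frac1{2\pi}\int h(t)e^{itu}\,dt$. We put $R(\lambda)=0$ for $\lambda<0$.
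\item[III.] Laplacians are nonnegative, and $|D|=\sqrt\Delta$ on $\R^{2}$.
\item[IV.] $k$ is a fixed smooth even function, positive on $(-1,1)$ and zero elsewhere, with $k\le k(0)=1$ and $\check k\ge0$. (Take a normalized convolution square of a bump function.) For $X\ge1$, the function $K_{X}(u)=X\check k(Xu)$ is a probability density.
\end{itemize}

\section{Unfolding and extracting the main terms}

\subsection{The translation surface}

The construction of Zemlyakov and Katok \cite{ZK} unfolds a rational polygon to a connected translation surface $M$. The group $G$ acts on $M$ by isometries, the element $\sigma$ having derivative $\sigma$, and $M/G=\overline P$. For a rational surface, the holonomy cover has the same properties. Let $\Sigma\subset M$ be the preimage of the vertices or cone points. If there are none, $P$ is a flat torus and we mark one point.

Let $\Delta$ be the Friedrichs Laplacian on $M$ and let $A=\sqrt\Delta$. Put $U_{\sigma}f=f\circ\sigma^{-1}$ and
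\[
\Pi=\frac1{|G|}\sum_{\sigma\in G}\chi(\sigma)U_{\sigma},
\]
where $\chi=\det$ in the Dirichlet case and $\chi=1$ otherwise. Points have zero capacity, so the form domain of $\Delta$ is $H^{1}(M)$. Odd or even extension identifies $H^{1}_{0}(P)$ or $H^{1}(P)$ with $\Pi H^{1}(M)$. Hence the $\lambda_{j}$ are the eigenvalues of $A$ on the range of $\Pi$. We fix an orthonormal basis $e_{i}$ of $L^{2}(M)$ with $Ae_{i}=\mu_{i}e_{i}$ and $\Pi e_{i}\in\{0,e_{i}\}$.

A \emph{saddle connection} is a straight segment which meets $\Sigma$ exactly at its endpoints. The closed geodesics in $M\setminus\Sigma$ form maximal \emph{cylinders} $C$, with circumference $\ell_{C}$ and area $|C|$. We count cylinders without orientation. All circumferences are at least $\ell_{0}$, the length of the shortest saddle connection. We need the following result of Masur \cite{Ma2} and Vorobets \cite[Theorem 1.8 and \S5]{Vo}.

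\begin{thmm}[Masur; Vorobets]
There are $O(X^{2})$ saddle connections of length at most $X$, and $O(X^{2})$ cylinders with $\ell_{C}\le X$. For all large $X$,
\begin{equation}\label{eq:vor}
\sum_{\ell_{C}\le X}|C|\gg X^{2}.
\end{equation}
\end{thmm}

In particular there are $O(X^{2})$ pairs $(C,m)$ with $m\ge1$ and $m\ell_{C}\le X$.

\subsection{The contribution of short times}

There are constants $\kappa$ and $c>0$ such that
\begin{equation}\label{eq:heat}
\sum_{j}e^{-s\lambda_{j}^{2}}=\frac{|P|}{4\pi s}+\varepsilon\frac{|\partial P|}{8\sqrt{\pi s}}+\kappa+O(e^{-c/s})\qquad(s\to0^{+}).
\end{equation}
This is proved in \cite{BS} for the Dirichlet problem and in \cite[Theorem 1]{Ko} for closed flat cone surfaces. The Neumann case follows by subtracting the Dirichlet trace from the trace on the double of $P$. In particular $N(\lambda)\ll1+\lambda^{2}$. These statements, and the next lemma, apply also to $M$.

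\begin{lem}\label{l:short}
There is $t_{0}>0$ such that, for $h\in C_{c}^{\infty}(-t_{0},t_{0})$ and $\lambda\ge1$,
\[
\int\check h(\lambda-\mu)\,dR(\mu)\ \text{ is negligible}\qquad;\qquad(\check h*R)(\lambda)=O(1).
\]
Both estimates are uniform on bounded subsets of $C_{c}^{\infty}(-t_{0},t_{0})$.
\end{lem}

\begin{proof}
Define an even tempered distribution $W$ by $\langle W,h\rangle=\int\check h\,dR-\kappa\check h(0)$ for even $h$. The function $L(z)=\langle W,e^{-zt^{2}}\rangle$ is the Laplace transform of the image $W_{*}$ of $W$ under $t\mapsto t^{2}$. It is holomorphic and of polynomial growth in $\Re z\ge1$. By \eqref{eq:heat}, $L(z)=O(e^{-4cz})$ for real $z\ge1$.

The Phragm\'en--Lindel\"of principle, applied in the two quadrants, shows that $e^{4cz}L(z)$ has polynomial growth in $\Re z\ge1$. So $W_{*}$ is supported in $[4c,\infty)$. Every smooth even function is a smooth function of $t^{2}$, and therefore $W$ vanishes on $(-t_{0},t_{0})$ for $t_{0}\le2\sqrt c$.

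It follows that $\int g\,dR=\kappa g(0)$ for $g(\mu)=\check h(\lambda-\mu)+\check h(\lambda+\mu)$. Both $g(0)$ and the contribution of $\check h(\lambda+\mu)$ are negligible. This proves the first estimate. It says that the derivative of $\check h*R$ decays rapidly, which gives the second.
\end{proof}

We fix $t_{0}\le\min\{1,\ell_{0}\}$ so that the lemma holds for both $P$ and $M$.

\section{An approximate expression for $R(\lambda)$}

Throughout this section $\lambda$ is large, and
\begin{equation}
1\le X\le\log\lambda\qquad;\qquad r=\lambda^{-1/2}\qquad;\qquad w=\lambda^{-2/5}.
\end{equation}
The main result is Proposition \ref{p:approx}.

\subsection{Trajectories that avoid the cone points}

For $\theta\in S^{1}$ put
\[
\mathcal T_{\theta}=\{s\theta+y\theta^{\perp}:\ -4w<s<X+4w,\ |y|<4w\}.
\]

\begin{mydef}
A pair $(x,\theta)\in M\times S^{1}$ is \emph{free} if there is a map $E:\mathcal T_{\theta}\to M\setminus\Sigma$ with $E(0)=x$ which is a translation in local charts. The pair is \emph{good} if:
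\begin{itemize}
\item[(a)] $(x,\theta)$ or $(x,-\theta)$ is free;
\item[(b)] whenever $\sigma\in G\setminus\{1\}$ and $|\sigma\theta-\theta|\le w$, no straight segment from $x$ with vector in $\mathcal T_{\theta}\cup\mathcal T_{-\theta}$ ends at $\sigma x$.
\end{itemize}
\end{mydef}

If $E(a)=E(b)$ with $a\ne b$, the segment $[a,b]$ maps to a closed geodesic, so $|a-b|\ge\ell_{0}$. Hence $E$ maps each disc of radius at most $4w$ in $\mathcal T_{\theta}$ isometrically onto a ball of $M$.

\begin{lem}\label{l:bad}
The pairs which are not good have measure $\lessapprox w^{2}$.
\end{lem}

\begin{proof}
The points within $6w$ of $\Sigma$ have area $O(w^{2})$, and we discard them.

Suppose that (a) fails. Take the open segment of length $8w$ centred at $x$ and perpendicular to $\theta$. Move it in the directions $\theta$ and $-\theta$ until it first meets $\Sigma$. Each motion stops before time $X+4w$. The two singular points reached are joined, inside the immersed rectangle swept out, by a saddle connection of some length $\ell\le3X$. The point $x$ is within $4w$ of it, and $\theta$ makes an angle $O(w/\ell)$ with it. So each saddle connection accounts for measure $O(\ell w\cdot w/\ell)=O(w^{2})$, and there are $O(X^{2})$ of them.

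Suppose that (b) fails, with an element $\sigma$ and a vector $v$. Since $G$ is finite and $\lambda$ is large, $\sigma$ is a reflection. Let $e$ be a unit vector with $\sigma e=-e$. Then $|\theta\cdot e|\le w/2$, and so $|v\cdot e|\ll Xw$.

Fix a decomposition of $M$ into flat triangles, with a base point in each. Let $x_{0}$ be the base point of the triangle containing $x$, and let $y$ be the vector from $x_{0}$ to $x$. The path $x_{0}\to x\to\sigma x\to\sigma x_{0}$ has length $O(X)$ and total displacement $v'=y+v-\sigma y$. The displacement of a path with given endpoints depends only on its homology class. Hence $v'$ takes $O(X^{b})$ values, where $b$ is the first Betti number of $M$. Since $2y\cdot e=v'\cdot e+O(Xw)$, the point $x$ lies in a set of area $\lessapprox w$. The direction $\theta$ lies in a set of measure $O(w)$.
\end{proof}

\subsection{Propagation of wave packets}

Fix a real radial function $\varphi\in C_{c}^{\infty}(B(0,1))$ with $\|\varphi\|_{2}=1$, and put
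\[
\phi_{\xi}(y)=r^{-1}\varphi(y/r)e^{i\xi\cdot y}\qquad;\qquad u_{t}=e^{-it|D|}\phi_{\xi}.
\]
If $x\in M$ is at distance at least $4w$ from $\Sigma$, let $\phi_{x,\xi}$ be the copy of $\phi_{\xi}$ in the chart centred at $x$. Note that $U_{\sigma}\phi_{x,\xi}=\phi_{\sigma x,\sigma\xi}$. We write $\theta=\xi/|\xi|$ and
\[
\mathcal G=\big\{(x,\xi):\ \lambda/4\le|\xi|\le4\lambda,\ (x,\theta)\text{ is good}\big\}.
\]
Fix also $\psi\in C_{c}^{\infty}(B(0,1))$ equal to $1$ on $B(0,1/2)$, and put $\psi_{t}(y)=\psi\big((y-t\theta)/2w\big)$.

\begin{lem}\label{l:prop}
Let $\lambda/4\le|\xi|\le4\lambda$. For $|t|\le X$, the $L^{2}$-norm of $u_{t}$ outside $B(t\theta,w)$ is negligible. If $(x,\theta)$ is free and $0\le t\le X$, then
\begin{equation}\label{eq:prop}
\big\|e^{-itA}\phi_{x,\xi}-E_{*}(\psi_{t}u_{t})\big\|_{2}\quad\text{is negligible},
\end{equation}
where $E_{*}$ transplants a function from $B(t\theta,2w)$ to $M$. If $(x,-\theta)$ is free, the same holds for $-X\le t\le0$.
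\end{lem}

\begin{proof}
Obtain $\tilde u_{t}$ from $u_{t}$ by multiplying its Fourier transform by $\psi\big((\eta-\xi)/\lambda^{11/20}\big)$. Since $\hat\varphi$ decays rapidly, $\|u_{t}-\tilde u_{t}\|_{2}$ is negligible.

Let $a(\eta)$ be a fixed polynomial, or a fixed polynomial divided by $|\eta|+\mu$ with $0\le\mu\le8\lambda$. Substituting $\eta=\xi+\zeta/r$ gives
\[
|a(D)\tilde u_{t}(y)|=\frac1{4\pi^{2}r}\bigg|\int e^{i\zeta\cdot(y-t\theta)/r}\,e^{-it\Theta(\zeta)}\,a(\xi+\zeta/r)\,\psi(\lambda^{-1/20}\zeta)\,\hat\varphi(\zeta)\,d\zeta\bigg|,
\]
where $\Theta(\zeta)=|\xi+\zeta/r|-|\xi|-\theta\cdot\zeta/r$. On the support of the integrand, $\nabla\Theta=O(\lambda^{1/20})$ and the higher derivatives of $\Theta$ are $O(1)$. Each integration by parts against the first exponential therefore gains a factor $X\lambda^{1/20}r/|y-t\theta|$. For $|y-t\theta|\ge w$ this is at most $X\lambda^{-1/20}$. Hence
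\begin{equation}\label{eq:tail}
a(D)\tilde u_{t}\ \text{ is negligible in }L^{2}\big(\R^{2}\setminus B(t\theta,w)\big).
\end{equation}
The case $a=1$ gives the first assertion.

Now put $f_{t}=E_{*}(\psi_{t}\tilde u_{t})\in C_{c}^{\infty}(M\setminus\Sigma)$. Let $\mu=\mu_{i}\le8\lambda$ and $z_{t}=(|D|+\mu)^{-1}\tilde u_{t}$. In the plane we have $(i\partial_{t}-\mu)\tilde u_{t}=(\Delta-\mu^{2})z_{t}$. By \eqref{eq:tail}, terms in which a derivative falls on $\psi_{t}$ are negligible. So, up to a negligible error in $L^{2}(M)$,
\[
(i\partial_{t}-\mu)f_{t}=(\Delta-\mu^{2})E_{*}(\psi_{t}z_{t}).
\]
The right side is orthogonal to $e_{i}$. Integrating in $t$, we see that $\langle f_{t}-e^{-itA}f_{0},e_{i}\rangle$ is negligible. There are $O(\lambda^{2})$ such indices $i$.

For the remaining indices, \eqref{eq:tail} gives $\|(\Delta-|\xi|^{2})^{n}f_{t}\|_{2}\ll_{n}\lambda^{31n/20}$ for every $n$, while $\mu_{i}^{2}-|\xi|^{2}\ge\lambda^{2}$. So the components of $f_{t}$ and $f_{0}$ with $\mu_{i}>8\lambda$ have negligible norm. Finally $\|f_{0}-\phi_{x,\xi}\|_{2}$ is negligible, and \eqref{eq:prop} follows. Negative times are treated in the same way.
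\end{proof}

For $x\in M\setminus\Sigma$, let $\mathcal V(x)$ be the set of vectors $v$ with $|v|\le2X$ such that the segment from $x$ with vector $v$ avoids $\Sigma$ and ends at $x$. It consists of $0$ and of two opposite vectors of length $m\ell_{C}$ for each pair $(C,m)$ with $x\in C$ and $m\ell_{C}\le2X$. Thus $|\mathcal V(x)|\ll X^{2}$.

\begin{lem}\label{l:matrix}
Let $(x,\xi)\in\mathcal G$ and $|t|\le X$, and put $c_{\sigma}(t)=\langle e^{-itA}\phi_{x,\xi},U_{\sigma}\phi_{x,\xi}\rangle$. Up to negligible errors,
\[
c_{1}(t)=\sum_{v\in\mathcal V(x)}\big\langle u_{t},\phi_{\xi}(\cdot-v)\big\rangle\qquad;\qquad c_{\sigma}(t)=0\quad(\sigma\ne1).
\]
\end{lem}

\begin{proof}
By unitarity, $c_{\sigma}(-t)=\overline{c_{\sigma^{-1}}(t)}$. Since $\mathcal V(x)=-\mathcal V(x)$, the sum over $v$ is also conjugated when $t$ changes sign. So it suffices to treat one sign of $t$, and we choose a sign for which \eqref{eq:prop} holds. Pulling $\phi_{\sigma x,\sigma\xi}$ back by $E$, we get, up to a negligible error,
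\begin{equation}\label{eq:lift}
c_{\sigma}(t)=\sum_{\substack{v\in B(t\theta,3w)\\E(v)=\sigma x}}\big\langle u_{t},\phi_{\sigma\xi}(\cdot-v)\big\rangle .
\end{equation}

Let $\sigma=1$. The domain of $E$ is convex, so for $v\in B(t\theta,3w)$ the condition $E(v)=x$ is equivalent to $v\in\mathcal V(x)$. The other elements of $\mathcal V(x)$ contribute negligibly, by Lemma \ref{l:prop}.

Let $\sigma\ne1$. If $|\sigma\theta-\theta|\le w$, the sum \eqref{eq:lift} is empty by (b). Otherwise $|\sigma\xi-\xi|\ge\lambda^{3/5}/4$. The sum has at most one term, and it is negligible by Plancherel's theorem.
\end{proof}

\subsection{Summing over the wave packets}

Call $h$ \emph{admissible} if it is smooth, is supported in $[-X,X]$, and has each derivative bounded independently of $X$ and $\lambda$. Then
\begin{equation}\label{eq:decay}
|\check h(u)|\ll_{B}X(1+|u|)^{-B}.
\end{equation}
For $\lambda/2\le\nu\le2\lambda$ define
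\[
S(h,\nu)=\frac{|M|}{2\pi}\int_{0}^{\infty}\check h(\nu-\mu)\mu\,d\mu+\sqrt{\frac{\nu}{2\pi^{3}}}\sum_{C}\sum_{m\ge1}\frac{|C|}{(m\ell_{C})^{1/2}}\sum_{\pm}h(\pm m\ell_{C})e^{\pm i(m\ell_{C}\nu-\pi/4)}.
\]
The mass of $e_{i}$ seen by the good packets is
\[
\varrho_{i}=\int_{\mathcal G}|\langle e_{i},\phi_{x,\xi}\rangle|^{2}\,\frac{dx\,d\xi}{4\pi^{2}}.
\]
We have $0\le\varrho_{i}\le1$. Indeed, extend the integral to all $\xi$ and to all $x$ at distance at least $4w$ from $\Sigma$. Then apply Plancherel's theorem in $\xi$, and use $\|\varphi\|_{2}=1$ in the integral over $x$.

\begin{lem}\label{l:good}
For admissible $h$ and $\lambda/2\le\nu\le2\lambda$,
\[
\sum_{i}\varrho_{i}\check h(\nu-\mu_{i})-S(h,\nu)\lessapprox\lambda^{1/5}\qquad;\qquad\sum_{\Pi e_{i}=e_{i}}\varrho_{i}\check h(\nu-\mu_{i})-\frac{S(h,\nu)}{|G|}\lessapprox\lambda^{1/5}.
\]
\end{lem}

\begin{proof}
Put $g(\mu)=\check h(\nu-\mu)$, so that $g(A)=\frac1{2\pi}\int h(t)e^{it\nu}e^{-itA}\,dt$. The two sums are the integrals over $\mathcal G$, against $dx\,d\xi/4\pi^2$, of $\langle g(A)\phi_{x,\xi},\phi_{x,\xi}\rangle$ and $\langle g(A)\phi_{x,\xi},\Pi\phi_{x,\xi}\rangle$. By Lemma \ref{l:matrix} they differ negligibly from $I$ and $I/|G|$, where
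\[
I=\int_{\mathcal G}\sum_{v\in\mathcal V(x)}\bigg(\int g(|\eta|)e^{i\eta\cdot v}\Psi(\eta-\xi)\,d\eta\bigg)\frac{dx\,d\xi}{4\pi^{2}}\qquad;\qquad\Psi(\zeta)=\frac{r^{2}|\hat\varphi(r\zeta)|^{2}}{4\pi^{2}}.
\]

Here $\Psi$ is a radial probability density. The inner integral is bounded by the radial function $|g(|\cdot|)|*\Psi$ of $\xi$. By \eqref{eq:decay}, this function has integral $O(X\lambda)$, of which a negligible part lies outside $\lambda/4\le|\xi|\le4\lambda$. By Lemma \ref{l:bad}, replacing $\mathcal G$ by $M\times\R^{2}$ changes $I$ by $\lessapprox w^{2}\lambda=\lambda^{1/5}$. After this replacement we integrate in $\xi$, in the direction of $\eta$, and in $x$. The result is
\[
\frac1{2\pi}\int_{0}^{\infty}g(\mu)\Big(|M|+2\sum_{m\ell_{C}\le2X}|C|\,J_{0}(m\ell_{C}\mu)\Big)\mu\,d\mu .
\]

Insert $J_{0}(z)=\sqrt{2/\pi z}\,\cos(z-\pi/4)+O(z^{-3/2})$, replace $\mu^{1/2}$ by $\nu^{1/2}$, and extend the integral to $\R$. By \eqref{eq:decay}, for $\ell\ge\ell_{0}$ this gives
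\[
\int_{0}^{\infty}g(\mu)J_{0}(\ell\mu)\mu\,d\mu=\sqrt{\frac{\nu}{2\pi\ell}}\sum_{\pm}h(\pm\ell)e^{\pm i(\ell\nu-\pi/4)}+O(X).
\]
Summing over the $O(X^{2})$ pairs $(C,m)$ proves the lemma.
\end{proof}

We now remove the weights $\varrho_{i}$ by positivity.

\begin{lem}\label{l:trace}
For admissible $h$,
\[
\sum_{j}\check h(\lambda-\lambda_{j})=\frac{S(h,\lambda)}{|G|}+O(\lambda^{1/4}).
\]
\end{lem}

\begin{proof}
Fix $h_{0}\in C_{c}^{\infty}(-t_{0},t_{0})$ with $\check h_{0}\ge0$ on $\R$ and $\check h_{0}\ge1$ on $[-1,1]$. No cylinder contributes to $S(h_{0},\nu)$. So Lemma \ref{l:short}, applied to $M$, shows that $\sum_{i}\check h_{0}(\nu-\mu_{i})-S(h_{0},\nu)$ is negligible. Subtracting the first estimate of Lemma \ref{l:good}, we find
\[
\sum_{|\mu_{i}-\nu|\le1}(1-\varrho_{i})\le\sum_{i}(1-\varrho_{i})\check h_{0}(\nu-\mu_{i})\lessapprox\lambda^{1/5}\qquad(\lambda/2\le\nu\le2\lambda).
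\]
Together with \eqref{eq:decay} this gives $\sum_{i}(1-\varrho_{i})|\check h(\lambda-\mu_{i})|\lessapprox\lambda^{1/5}$, since the $\mu_{i}$ outside $[\lambda/2,2\lambda]$ contribute negligibly. Now use the second estimate of Lemma \ref{l:good}.
\end{proof}

\subsection{The sum over cylinders}

\begin{mydef}
For $X\ge1$ and $\lambda\in\R$, put
\[
F_{X}(\lambda)=\sum_{C}\sum_{m\ge1}\frac{|C|}{(m\ell_{C})^{3/2}}\,k\Big(\frac{m\ell_{C}}{X}\Big)\cos\Big(m\ell_{C}\lambda+\frac\pi4\Big)\qquad;\qquad\gamma=\frac{\sqrt2}{\pi^{3/2}|G|}.
\]
\end{mydef}

\begin{prop}\label{p:approx}
For large $\lambda$, uniformly for $1\le X\le\log\lambda$,
\begin{equation}\label{eq:approx}
(K_{X}*R)(\lambda)=-\gamma\,\lambda^{1/2}F_{X}(\lambda)+O(\lambda^{1/4}).
\end{equation}
\end{prop}

\begin{proof}
Fix an even function $h_{1}\in C_{c}^{\infty}(-t_{0},t_{0})$ equal to $1$ near $0$, and put
\[
h_{2}(t)=h_{1}(t)k(t/X)\qquad;\qquad h(t)=\frac{(1-h_{1}(t))\,k(t/X)}{it}.
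\]
Then $K_{X}=\check h_{2}+(\check h)'$, and $\check h_{2}*R=O(1)$ by Lemma \ref{l:short}.

The function $h$ is admissible and vanishes near $0$. So all moments of $\check h$ vanish, and $\int_{0}^{\infty}\check h(\lambda-\mu)\mu^{n}\,d\mu$ is negligible for $n=0,1$. Hence, by Lemma \ref{l:trace},
\[
\big((\check h)'*R\big)(\lambda)=\int\check h(\lambda-\mu)\,dR(\mu)=\frac{S(h,\lambda)}{|G|}+O(\lambda^{1/4}),
\]
and the first term of $S(h,\lambda)$ is negligible. Finally, for $\ell\ge\ell_{0}$,
\[
\sum_{\pm}h(\pm\ell)e^{\pm i(\ell\lambda-\pi/4)}=-\frac{2}{\ell}\,k(\ell/X)\cos\Big(\ell\lambda+\frac\pi4\Big).\qedhere
\]
\end{proof}

\noindent\textbf{Remark.} For the torus $\R^{2}/2\pi\Z^{2}$, the frequency $2\pi\sqrt n$ has coefficient $-r_{2}(n)/(\pi n^{3/4})$ in $-\gamma F_X$, apart from the factor $k$. So \eqref{eq:approx} reduces to a smoothed form of Hardy's series for $\mathcal P(\lambda)$.

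\section{Negative values and proofs of Theorems \ref{t1} and \ref{t2}}

\subsection{Aligning the phases}

\begin{lem}\label{l:box}
There are constants $X_{0}\geq1$ and $c_{1},C_{1}>0$ such that, for $X\ge X_{0}$ and $T>0$,
\[
\operatorname{meas}\big\{\lambda\in[0,T]:F_{X}(\lambda)\ge c_{1}X^{1/2}\big\}\ge Te^{-C_{1}X^{2}}.
\]
\end{lem}

\begin{proof}
Let $L_{1},\dots,L_{n}$ be the numbers $m\ell_{C}\le X$, so that $n\ll X^{2}$. Cover $(\R/2\pi\Z)^{n}$ by $24^{n}$ closed cubes of side $\pi/12$. For one of them, the compact set of $\lambda\in[0,T]$ with $(L_{j}\lambda)_{j}$ in the cube has measure at least $24^{-n}T$. Translate this set so that its least element becomes $0$.

On the translated set every $L_{j}\lambda$ is within $\pi/12$ of $2\pi\Z$, so every cosine occurring in $F_{X}$ is at least $1/2$. Keep only the terms with $m=1$ and $\ell_{C}\le X/2$. By \eqref{eq:vor},
\[
F_{X}(\lambda)\gg X^{-3/2}\sum_{\ell_{C}\le X/2}|C|\gg X^{1/2}.\qedhere
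\]
\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t2} and of the Corollary}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $X=\max\{X_{0},(q/4C_{1})^{1/2}\}$. Then $X^{2}\asymp q$, and $e^{C_{1}X^{2}}\le T^{1/4}$ for large $T$. By Lemma \ref{l:box} there is a set $\mathcal B\subset[T^{2/3},T/2]$ of measure at least $\frac14Te^{-C_{1}X^{2}}$ on which $F_{X}\ge c_{1}X^{1/2}$. For $\lambda\in\mathcal B$ we have $X\le\log\lambda$, so Proposition \ref{p:approx} gives
\[
-(K_{X}*R)(\lambda)\gg\lambda^{1/2}X^{1/2}.
\]

Let $f(\mu)=\max\{0,-R(\mu)/\mu^{1/2}\}$ on $[\sqrt T,T]$, and let $f=0$ elsewhere. The points $\mu$ with $|\mu-\lambda|>\lambda/2$ contribute $O(1)$ to the convolution. Since $K_{X}\ge0$,
\[
-(K_{X}*R)(\lambda)\le(2\lambda)^{1/2}(K_{X}*f)(\lambda)+O(1)\qquad(\lambda\in\mathcal B).
\]
Thus $K_{X}*f\gg X^{1/2}$ on $\mathcal B$. By Young's inequality,
\[
T^{-1/q}\|f\|_{q}\ge T^{-1/q}\|K_{X}*f\|_{q}\gg X^{1/2}\Big(\tfrac14e^{-C_{1}X^{2}}\Big)^{1/q}\gg q^{1/4}.\qedhere
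\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $q=\log T$ in \eqref{eq:mom}, and bound the mean by the supremum.
\end{proof}

\begin{proof}[Proof of the Corollary]
Nearby $n$-gons are related by piecewise linear maps whose derivatives are close to the identity. By the min--max principle, each $\lambda_{j}$ is therefore continuous in the polygon. So $R(\lambda)$ is upper semicontinuous in the polygon for fixed $\lambda$, and for each integer $m\ge2$ the set
\[
\bigcup_{\lambda\ge m}\big\{P:\ \omega(\lambda)R(\lambda)<-m\lambda^{1/2}(\log\lambda)^{1/4}\big\}
\]
is open. By Theorem \ref{t1} it contains all rational $n$-gons. These are dense, as one sees by turning each side slightly into a direction in $\pi\mathbb Q$. Take the intersection over $m$.
\end{proof}

\section{The arithmetic of cylinder lengths and proof of Theorem \ref{t3}}

From now on we remove from $\Sigma$ all points of cone angle $2\pi$. This only merges cylinders of equal circumference, so sums weighted by $|C|$ are unchanged. Let $\hol:H_{1}(M;\Z)\to\R^{2}$ be the displacement homomorphism. The coordinates of its values are the \emph{periods} of $M$. We identify a cylinder with the homology class of its core curve, which is defined up to sign. Then $\ell_{C}=|\hol(C)|$.

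Fix a generalized limit $\operatorname{Lim}$ as $Y\to\infty$, taken along an ultrafilter. For a set $\mathcal A$ of cylinders put
\[
\dens(\mathcal A)=\operatorname{Lim}\ \frac1{\log Y}\sum_{C\in\mathcal A,\ \ell_{C}\le Y}\frac{|C|}{\ell_{C}^{2}}.
\]
By the quadratic upper bound, $\dens$ is a finite and finitely additive measure. It does not change if the cutoff $Y$ in the sum is multiplied by a constant. Our goal is the following.

\begin{prop}\label{p:field}
There is $c_{0}=c_{0}(M)>0$ such that $\dens\{C:\ell_{C}\notin\K\}\ge c_{0}$ for every finitely generated field $\K\subset\R$.
\end{prop}

\subsection{Three lemmas on the homology classes of cylinders}

In this subsection $M$ has genus at least two. Orbit closures are taken for the action of $SL_{2}(\R)$ on a stratum of translation surfaces. Let $a_{t}=\operatorname{diag}(e^{t},e^{-t})$, and let $r_{\vartheta}$ be the rotation by $\vartheta$. We use the following results, each valid for every translation surface.

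\begin{itemize}
\item[(D1)] (Masur \cite{Ma1}; Kerckhoff, Masur and Smillie \cite{KMS}.) The directions of cylinders are dense. The straight-line flow is uniquely ergodic in almost every direction.

\item[(D2)] (Eskin, Mirzakhani and Mohammadi \cite[Theorems 2.1, 2.6 and 2.12]{EMM}, building on \cite{EMi}.) As $T\to\infty$, the uniform measure on $\{a_{t}r_{\vartheta}M:0\le t\le T,\ 0\le\vartheta<2\pi\}$ converges weakly to a probability measure. This measure is determined by the orbit closure of $M$, which is its support. Moreover, the limit
\[
\mathfrak c(M)=\lim_{Y\to\infty}\frac1{\log Y}\sum_{\ell_{C}\le Y}\frac{|C|}{\ell_{C}^{2}}
\]
exists and depends only on the orbit closure.

\item[(D3)] (Wright \cite[Theorem 1.1]{Wr}.) Apply the same shear to all the cylinders in a given direction, and leave the rest of the surface unchanged. The resulting surface lies in the orbit closure of $M$.
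\end{itemize}

The counting statement in \cite{EMM} is written without the weight $|C|$, and the weighted form has the same proof. One applies the equidistribution to the continuous function $\sum_{C}|C|f(\ell_{C})$ with $f\in C_{c}(0,\infty)$, using the uniform integrability proved by Eskin and Masur \cite[\S5]{EMa}.

Let $\theta$ be the direction of a cylinder. Let $C_{1},\dots,C_{s}$ be all the cylinders parallel to $\theta$, oriented by $\theta$, with circumferences $\ell_{i}$ and heights $h_{i}$. Let $V\subset\R^{s}$ be the smallest rational subspace containing the vector $(h_{i}/\ell_{i})_{i}$. For $\mathbf m\in V\cap\Z^{s}$ and $z\in H_{1}(M;\Z)$ put
\[
\tau(z)=\sum_{i}m_{i}(z\cdot C_{i})\,C_{i}\qquad;\qquad\eta(z)=\sum_{i}m_{i}\ell_{i}\,(z\cdot C_{i}),
\]
where $z\cdot C_{i}$ is the intersection number. We call $(\theta,\tau,\eta)$ a \emph{twist}. Here $\eta\in H^{1}(M;\R)$, and
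\begin{equation}\label{eq:twist}
\tau\circ\tau=0\qquad;\qquad\hol(\tau z)=\eta(z)\,\theta .
\end{equation}

The first lemma uses the equidistribution of cylinders near a uniquely ergodic direction, an idea from \cite{BGKT}.

\begin{lem}\label{l:span}
Let $I$ be a nonempty open arc of directions. Both coordinates of $\hol$ are real linear combinations of classes $\eta$ of twists with $\theta\in I$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the span of these classes. Since $V\cap\Z^{s}$ spans $V$, the space $\mathcal S$ contains the Poincar\'e dual of $z_{\theta}=\sum h_{i}C_{i}$ for each cylinder direction $\theta\in I$.

Let $\theta_{*}\in I$ be a uniquely ergodic direction containing no saddle connection. By (D1), choose cylinder directions $\theta_{n}\to\theta_{*}$. Let $A_{n}$ be the area of the union of the cylinders in direction $\theta_{n}$, and let $\mathfrak m_{n}$ be normalized area on this union. Consider a weak limit $\mathfrak m$ of the $\mathfrak m_{n}$.

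A closed geodesic spends a fraction $O(\rho)$ of its length within distance $\rho$ of $\Sigma$, so $\mathfrak m(\Sigma)=0$. Also $\int\partial_{\theta_{*}}f\,d\mathfrak m=0$ for $f\in C_{c}^{\infty}(M\setminus\Sigma)$, so $\mathfrak m$ is locally invariant under the flow in direction $\theta_{*}$. The finitely many singular trajectories have infinite length, and hence carry no mass. By unique ergodicity, $\mathfrak m$ is normalized area on $M$.

Every cohomology class is represented by a smooth closed form $\alpha$ vanishing near $\Sigma$. For such a form,
\[
\frac1{A_{n}}\int_{z_{\theta_{n}}}\alpha=\int\alpha(\theta_{n})\,d\mathfrak m_{n}\longrightarrow\int\alpha(\theta_{*})\,d\mathfrak m .
\]
This says that the Poincar\'e dual of $z_{\theta_{n}}/A_{n}$ tends to $\pm\,\theta_{*}^{\perp}\cdot\hol/|M|$. As $\mathcal S$ is closed, it contains $\theta_{*}^{\perp}\cdot\hol$. Now take two non-parallel choices of $\theta_{*}$.
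\end{proof}

\begin{lem}\label{l:cover}
Let $p$ be a prime, $\alpha\in H^{1}(M;\F_{p})$, and $(\theta,\tau,\eta)$ a twist. Then
\[
\dens\{C:\alpha(C)=0,\ \alpha(\tau C)\ne0\}=\frac1p\,\dens\{C:\alpha(\tau C)\ne0\}.
\]
\end{lem}

\begin{proof}
We may assume $\alpha\ne0$. Let $M_{\alpha}$ be the connected unramified cyclic cover of degree $p$ defined by $\alpha$. A cylinder with $\alpha(C)=0$ lifts to $p$ copies of itself. Any other cylinder lifts to one cylinder of area $p|C|$ and circumference $p\ell_{C}$. Every cylinder of $M_{\alpha}$ arises in this way. Therefore
\begin{equation}\label{eq:cover}
\mathfrak c(M_{\alpha})=\Big(p-\frac1p\Big)\dens\{C:\alpha(C)=0\}+\frac1p\,\mathfrak c(M).
\end{equation}

For $\mathbf t\in\R^{s}$, shear each $C_{i}$ through $t_{i}$ full turns, and lift this deformation to $M_{\alpha}$. Call the result $M_{\alpha}(\mathbf t)$. A Dehn twist repeated $p$ times acts trivially on $H_{1}(M;\F_{p})$, so $M_{\alpha}(\mathbf t)$ is a continuous function of $\mathbf t\in(\R/p\Z)^{s}$.

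By (D3), applied to $M_{\alpha}$, the surface $M_{\alpha}(\mathbf t)$ lies in the orbit closure of $M_{\alpha}$ when $\mathbf t$ is a multiple of $(h_{i}/\ell_{i})_{i}$. By Kronecker's theorem the same holds for all $\mathbf t\in V$. Take $\mathbf t$ to be an integer multiple of $\mathbf m$. The base surface is then $M$ again, with its marking changed by a product of Dehn twists. It follows that $M_{\alpha+j\alpha\circ\tau}$ lies in the orbit closure of $M_{\alpha}$ for every $j\in\F_{p}$.

Since $\tau\circ\tau=0$, this relation is symmetric, so the two orbit closures are equal. By (D2) and \eqref{eq:cover}, the density $\dens\{C:\alpha(C)+j\alpha(\tau C)=0\}$ does not depend on $j$. Averaging over $j$ gives
\[
\dens\{C:\alpha(C)=0\}=\frac1p\,\dens\{C:\alpha(\tau C)\ne0\}+\dens\{C:\alpha(C)=\alpha(\tau C)=0\}.\qedhere
\]
\end{proof}

\begin{lem}\label{l:nonzero}
There are $c_{2}>0$ and $p_{0}$, depending only on $M$, with the following property. Let $p>p_{0}$ be a prime, and let $\Phi:H_{1}(M;\Z)\to\F_{p}^{2}$ be a homomorphism which is nonzero on some cylinder. Then $\dens\{C:\Phi(C)\ne0\}\ge c_{2}$.
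\end{lem}

\begin{proof}
Let $\Lambda$ be the lattice of integral classes in the rational span of the cylinders. Choose cylinders $D_{1},\dots,D_{n}$ forming a basis of this span. Let $p_{0}$ be the index in $\Lambda$ of the lattice they generate.

Cylinders persist under small deformations. So $M$ has a neighbourhood $\mathcal U$ in its stratum such that every $M'\in\mathcal U$ admits a homeomorphism $M\to M'$ taking the classes $D_{i}$ to classes of cylinders of area $\gg1$ and circumference at most some constant $L$.

Suppose $gM\in\mathcal U$ with $g\in SL_{2}(\R)$. Pulling back by $g$ gives cylinders $D_{1}',\dots,D_{n}'$ on $M$ with $|D_{i}'|\gg1$ and $|g\hol(D_{i}')|\le L$. They lie in $\Lambda$, and they are the images of the $D_{i}$ under an automorphism of $H_{1}(M;\Z)$. Hence they too generate a sublattice of index $p_{0}$ in $\Lambda$. So they generate $\Lambda/p\Lambda$, and $\Phi(D_{i}')\ne0$ for some $i$.

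By (D2), the set of $(t,\vartheta)$ with $0\le t\le T$ and $a_{t}r_{\vartheta}M\in\mathcal U$ has measure $\gg T$ for large $T$. On the other hand, the inequality $|a_{t}r_{\vartheta}\hol(C)|\le L$ forces $e^{t}\ge\ell_{C}/L$, and confines $\vartheta$ to a set of measure $O(e^{-t}/\ell_{C})$. So it holds on a set of $(t,\vartheta)$ of measure $O(\ell_{C}^{-2})$. Therefore
\[
\sum_{\Phi(C)\ne0,\ \ell_{C}\le Le^{T}}\frac{|C|}{\ell_{C}^{2}}\gg T,
\]
with a constant independent of $p$ and $\Phi$.
\end{proof}

\subsection{Reduction modulo a prime}

\begin{proof}[Proof of Proposition \ref{p:field}]
Assume first that $M$ has genus at least two. Apply Lemma \ref{l:span} to two disjoint arcs in an open half-circle. This gives two finite families of twists $(\theta_{j},\tau_{j},\eta_{j})$, indexed by $J_{1}$ and $J_{2}$. The classes $\eta_{j}$ of each family span a space containing both coordinates of $\hol$. The number $b=|J_{1}|+|J_{2}|$ depends only on $M$.

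Choose a finitely generated ring $\mathcal O\subset\R$ whose field of fractions contains $\K$, and which contains:
\begin{itemize}
\item the periods, the values of the $\eta_{j}$ on $H_{1}(M;\Z)$, and the coordinates of the $\theta_{j}$;
\item the coefficients expressing $\hol$ in terms of each of the two families;
\item the numbers $1/\det(\theta_{i},\theta_{j})$ for $i\in J_{1}$ and $j\in J_{2}$, and the number $\ell_{D}^{-2}$ for one cylinder $D$.
\end{itemize}
The integral closure of such a ring in its field of fractions is again finitely generated, so we may take $\mathcal O$ integrally closed.

There are homomorphisms $\mathcal O\to\F_{p}$ for infinitely many primes $p$. Indeed, $\mathcal O\otimes\mathbb Q$ has a number field as a quotient, and a number field has infinitely many primes of degree one. Fix such a homomorphism $u\mapsto\bar u$ with $p>\max\{p_{0},2\}$, and put $\Phi=\overline{\hol}$.

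If $\ell_{C}\in\K$, then $\ell_{C}\in\mathcal O$, because $\ell_{C}^{2}\in\mathcal O$. Writing $Q(u,v)=u^{2}+v^{2}$, we conclude that
\begin{equation}\label{eq:square}
\ell_{C}\in\K\quad\Longrightarrow\quad Q(\Phi(C))\text{ is a square in }\F_{p}.
\end{equation}
The Legendre symbols of $1+a^{2}$, for $a\in\F_{p}$, have sum $-1$. So there are at least $(p-1)/2$ lines through the origin in $\F_{p}^{2}$ on whose nonzero points $Q$ is a non-square. None of them contains a vector $\bar\theta_{j}$, since $Q(\bar\theta_{j})=1$.

We have $\Phi(D)\ne0$, so $\dens\{C:\Phi(C)\ne0\}\ge c_{2}$ by Lemma \ref{l:nonzero}. Put
\[
\mathcal A_{j}=\big\{C:\ \bar\eta_{j}(C)\ne0,\ \Phi(C)\notin\F_{p}\bar\theta_{j}\big\}.
\]
If $\Phi(C)\ne0$, there are $i\in J_{1}$ and $j\in J_{2}$ with $\bar\eta_{i}(C)\ne0$ and $\bar\eta_{j}(C)\ne0$. The vectors $\bar\theta_{i}$ and $\bar\theta_{j}$ are independent, so $C\in\mathcal A_{i}\cup\mathcal A_{j}$. Hence $\dens(\mathcal A_{j})\ge c_{2}/b$ for some $j$, which we fix.

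Let $\mathfrak l$ be one of the $p$ lines other than $\F_{p}\bar\theta_{j}$, and let $f$ be a linear form with kernel $\mathfrak l$. Put $\alpha=f\circ\Phi$. By \eqref{eq:twist}, $\alpha\circ\tau_{j}=f(\bar\theta_{j})\,\bar\eta_{j}$, and $f(\bar\theta_{j})\ne0$. Lemma \ref{l:cover} shows that
\[
\dens\{C:\Phi(C)\in\mathfrak l,\ \bar\eta_{j}(C)\ne0\}
\]
is independent of $\mathfrak l$. This remains true when the cylinders with $\Phi(C)=0$ are removed. So each of the $p$ lines carries exactly a fraction $1/p$ of $\dens(\mathcal A_{j})$. By \eqref{eq:square},
\[
\dens\{C:\ell_{C}\notin\K\}\ge\frac{p-1}{2p}\,\dens(\mathcal A_{j})\ge\frac{c_{2}}{3b}.
\]

Finally let $M$ be a torus. Its cylinders correspond to the primitive classes in $H_{1}(M;\Z)=\Z^{2}$, up to sign, and each has area $|M|$. Take $\mathcal O$ finitely generated and integrally closed, containing the periods and $1/|M|$, with $\K$ in its field of fractions. Then $\Phi$ is an isomorphism modulo $p$. The primitive vectors in a large disc are equidistributed among the $p+1$ lines modulo $p$. So \eqref{eq:square} gives the result, with $c_{0}$ equal to a quarter of the total density.
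\end{proof}

\subsection{Proof of Theorem \ref{t3}}

\begin{proof}
Suppose that $R(\lambda)/\lambda^{1/2}$ is bounded above for $\lambda\ge1$. Fix $X$ and let $\lambda\to\infty$ in \eqref{eq:approx}. Since $K_{X}$ is a probability density, we get $\liminf F_{X}(\lambda)\ge-H$, with $H$ independent of $X$. As $F_{X}$ is almost periodic,
\begin{equation}\label{eq:hyp}
F_{X}(s)\ge-H\qquad\text{for all }s\in\R\text{ and }X\ge1.
\end{equation}

Let $Z\ge1$, and let $\K$ be the field generated by the periods and by the finitely many lengths $\ell_{C}\le Z^{2}$. Write $F_{X}=F_{X}^{\flat}+F_{X}^{\sharp}$, where $F_{X}^{\sharp}$ collects the terms with $\ell_{C}\notin\K$.

Each frequency of $F_{X}^{\sharp}$ lies outside $\K$ and has its square in $\K$. So it has trace zero from any finite extension of $\K$ containing it. Hence the rational spans of the frequencies of $F_{X}^{\flat}$ and of $F_{X}^{\sharp}$ meet only in $0$. Kronecker's theorem now gives $\inf F_{X}=\inf F_{X}^{\flat}+\inf F_{X}^{\sharp}$. Since $F_{X}^{\flat}$ has mean zero, its infimum is at most $0$. So \eqref{eq:hyp} implies
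\begin{equation}\label{eq:sharp}
F_{X}^{\sharp}(s)\ge-H\qquad\text{for all }s\in\R\text{ and }X\ge1.
\end{equation}

All frequencies of $F_{X}^{\sharp}$ exceed $Z^{2}$. We test \eqref{eq:sharp} against a gamma density. Let $0<\delta\le\frac12$ and $\beta=\frac12+\delta$. For $\ell\ge Z$,
\begin{align*}
\int_{0}^{\infty}\frac{Z^{\beta}s^{\beta-1}e^{-Zs}}{\Gamma(\beta)}\cos\Big(\ell s+\frac\pi4\Big)ds
&=-\Big(1+\frac{\ell^{2}}{Z^{2}}\Big)^{-\beta/2}\sin\Big(\frac{\pi\delta}2-\beta\arctan\frac Z\ell\Big)\\
&\le\Big(1+\frac{\ell^{2}}{Z^{2}}\Big)^{-\beta/2}\Big(-\delta+\frac Z\ell\Big)
\le-\frac{\delta Z^{1/2}}{2\,\ell^{1/2+\delta}}+\Big(\frac Z\ell\Big)^{3/2}.
\end{align*}
Integrate \eqref{eq:sharp} against this density, use the last bound in each term, and let $X\to\infty$. Both resulting series converge absolutely, by the quadratic upper bound. Keeping only $m=1$ in the first series, we obtain
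\[
\frac{\delta Z^{1/2}}2\sum_{\ell_{C}\notin\K}\frac{|C|}{\ell_{C}^{2+\delta}}\le H+Z^{3/2}\sum_{\ell_{C}>Z^{2}}\ \sum_{m\ge1}\frac{|C|}{(m\ell_{C})^{3}}\le H+O(1),
\]
where the implied constant does not depend on $Z$ or $\delta$.

Take $\delta=1/\log Y$ and restrict the sum on the left to $\ell_{C}\le Y$, where $\ell_{C}^{-\delta}\ge1/e$. Passing to the generalized limit in $Y$ and using Proposition \ref{p:field}, we find
\[
\frac{c_{0}}{2e}\,Z^{1/2}\le H+O(1).
\]
The constant $c_{0}$ does not depend on $\K$, so this fails for large $Z$. This contradiction proves the theorem.
\end{proof}

\end{document}
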